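\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Open problem}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}
\newcommand{\M}{\mathcal M}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\eps}{\varepsilon}
\newcommand{\tW}{\widetilde W}
\newcommand{\tV}{\widetilde V}
\newcommand{\step}[1]{\medskip\noindent\textit{#1.}}

\title[Minimal time for a KdV system]{On the minimal time of local controllability of a KdV system for critical lengths}
\author{Claude}
\date{Autonomous unpublished manuscript}

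\begin{document}

\begin{abstract}
We study the nonlinear KdV equation on $(0,L)$ with Dirichlet conditions and a right Neumann control in $L^2$. At a critical length $L\notin2\pi\N$, local controllability is known to hold in large time and to fail in small time. We locate the threshold. When the unreachable space of the linearized system is a plane, rotating with frequency $p$, the minimal time is $\pi/p$ for all but finitely many lengths. In every dimension, and again with finitely many exceptions, we compute the minimal time when $3$ divides the integer $3L^2/4\pi^2$, and we bound it explicitly from both sides otherwise. This answers a question of Coron, Koenig and Nguyen, except for finitely many lengths and for the threshold time itself.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the time needed to control, near the origin, the system
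\begin{equation}\label{kdv}
\left\{\begin{array}{ll}
y_t+y_x+y_{xxx}+yy_x=0&\text{in }(0,T)\times(0,L),\\[3pt]
y(t,0)=y(t,L)=0,\quad y_x(t,L)=u(t)&\text{in }(0,T),\\[3pt]
y(0,\cdot)=y_0&\text{in }(0,L).
\end{array}\right.
\end{equation}
States lie in $L^2(0,L)$, whose norm is written $\|\cdot\|$, and controls lie in $L^2(0,T)$. The system is \emph{locally null controllable at time $T$} if, for every $\eps>0$, all sufficiently small $y_0$ can be steered to $y(T)=0$ with $\|u\|_{L^2}<\eps$. We write $T_{\min}(L)$ for the infimum of these times.

\subsection{Bibliography}
Rosier \cite{R} proved that $T_{\min}(L)=0$ unless $L$ is \emph{critical}, which means that
\[
L=2\pi\sqrt{N/3},\qquad N=k^2+kl+l^2,\qquad k,l\in\N_*.
\]
At a critical length, the states that the linearized system reaches from $0$, in any positive time, form the orthogonal complement of a finite-dimensional space $\M\ne\{0\}$. Suppose that $L\notin2\pi\N$, and that $N$ has $n$ representations with $k>l\ge1$. Each of them defines a frequency
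\[
p=\frac{(2k+l)(k-l)(k+2l)}{(3N)^{3/2}} .
\]
We list these as $p_1<\dots<p_n$. The space $\M$ is a sum of $n$ planes, which the free linear flow rotates with these frequencies \cite{C,CC09}.

Using the power series method of Coron and Cr\'epeau \cite{CC04}, Cerpa \cite{C} obtained local exact controllability for $T>\pi/p_1$ when $n=1$. For general $n$, Cerpa and Cr\'epeau \cite[p.~463]{CC09} obtained it for $T>T^>$, where $T^>$ is a sum of the $\pi/p_j$ with weights $1,\dots,n$.

Coron, Koenig and Nguyen \cite{CKN} found the first small-time obstruction, for $3\nmid N$ and controls small in $H^1$. Niu and Xiang \cite{NX} treated $3\mid N$ with controls small in $H^{4/3}$. Zhuo and Liu \cite{ZL} then reached the $L^2$ setting and proved $T_{\min}(L)>0$ at every critical length. They also showed that $T_{\min}(L)=\infty$ for $L\in2\pi\N_*$, contrary to the main statement of \cite{CC04}, which we do not use.

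For $L\notin2\pi\N$, all these obstructions concern times below an unspecified small constant. The optimal time, and in particular whether it is $T^>$, is the subject of \cite[Open problem 1.5]{CKN}. It is left open in \cite[Remark 1.5]{ZL}.

\subsection{Statement of the result}
From now on, $L$ is critical and $L\notin2\pi\N$. Let $\cP$ be the real span of the functions $\cos p_jt$ and $\sin p_jt$, and set
\[
T^\sharp=\sup\{T:\ \text{some }\theta\in\cP\setminus\{0\}\text{ is nonnegative on }[0,T]\}.
\]
Every $\theta\in\cP$ satisfies $\sum_{e\in\{0,1\}^n}\theta(t+\sum_je_j\pi/p_j)=0$. Therefore
\begin{equation}\label{sharp}
\pi/p_1\le T^\sharp\le\textstyle\sum_j\pi/p_j .
\end{equation}

\begin{theorem}\label{main}
There is an absolute constant $L_0$ such that the following holds for every critical length $L\ge L_0$ with $L\notin2\pi\N$.
\begin{enumerate}
\item[(a)] If $\dim\M=2$, then $T_{\min}(L)=\pi/p_1$.
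\item[(b)] If $3\mid N$, then $T_{\min}(L)=T^\sharp$, whatever the dimension of $\M$.
\item[(c)] In all cases, $\pi/p_1\le T_{\min}(L)\le T^\sharp$.
\end{enumerate}
\end{theorem}

For example, (a) gives $T_{\min}=21\sqrt{21}\,\pi/20$ for $N=7\cdot4^j$ with $j$ large. Case (b) contains infinitely many lengths with any prescribed $n$, such as those with $N=3\cdot7^{2n-1}4^j$.

Theorem \ref{main} rests on a criterion that holds at all lengths. Write $\cL=\partial_t+\partial_x+\partial_x^3$. For an open interval $I$, let $\cZ(I)$ be the space of real $y\in C^\infty(\R\times[0,L])$ with $\cL y=0$, $y(t,0)=y(t,L)=0$, and time support compact in $I$. Let $\cS$ be the space of free solutions of the linearized system with data in $\M$. For $\Psi\in\cS$ put
\[
Q_\Psi(y)=\int_\R\int_0^Ly^2\Psi_x\,dx\,dt,\qquad
T^Q=\sup\{T:\ Q_\Psi\ge0\text{ on }\cZ(0,T)\text{ for some }\Psi\in\cS\setminus\{0\}\}.
\]

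\begin{theorem}\label{crit}
Let $L\notin2\pi\N$ be any critical length.
\begin{enumerate}
\item[(i)] If $T<T^Q$, there are $\psi\in C_c^\infty(0,L)$ and $c,\eps_0>0$ such that the solution of \eqref{kdv} with $y_0=r\psi$ satisfies $\|y(T)\|\ge cr$ whenever $0<r<\eps_0$ and $\|u\|_{L^2}<\eps_0$.
\item[(ii)] If $T>T^\sharp$, or if $n=1$ and $T>T^Q$, then any sufficiently small $y_0,y_T\in L^2(0,L)$ are joined in time $T$ by a control with $\|u\|_{L^2}\le C(\|y_0\|+\|y_T\|)^{1/2}$.
\end{enumerate}
In particular $T^Q\le T_{\min}\le T^\sharp$, and $T_{\min}=T^Q$ whenever $\dim\M=2$.
\end{theorem}

Thus $T^>$ is optimal for all but finitely many lengths with $n=1$. By \eqref{sharp}, it is never optimal for $n\ge2$. The initial data in (i) are smooth, so the lower bounds persist for stronger norms on states and controls. In particular, for $L\ge L_0$ the time $\pi/p$ in \cite[Theorem 6.1]{CKN}, which concerns $H^1$ controls, cannot be reduced.

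We fall short of a complete answer in three respects.

\begin{question}
Can $L_0$, which we have not computed, be removed from Theorem \ref{main}? What is $T_{\min}$ when $n\ge2$ and $3\nmid N$? Does controllability hold at the time $T_{\min}$ itself?
\end{question}

\subsection{Ideas of the analysis}
As in \cite{CKN}, the Fourier transform in time parametrizes $\cZ(I)$ by a scalar function $v$ supported in $I$, and $Q_\Psi$ is described by an entire function $K$. We observe that, on an interval of length $\pi/p$, \emph{every} nonnegative entire function of small order gives a nonnegative form. The function $K$ may change sign, because of waves that cross $(0,L)$ slowly. A high-order Poincar\'e inequality shows that a compactly supported $v$ cannot carry enough of these waves. When $3\mid N$, a propagation argument handles every nonnegative weight in $\cP$.

To pass to the nonlinear system, we use the zero-energy solution of the Lax equations, that is, Miura's transformation \cite{M}. Its use for \eqref{kdv}, and the correction that removes the worst cubic term, are due to Zhuo and Liu \cite{ZL}. They build from it a quantity that is monotone for short times. We derive instead a G\aa rding inequality that holds up to the time $T^Q$, and we conclude by compactness and time translations. The description of a minimal time through the sign of a quadratic form goes back to Beauchard and Morancey \cite{BM}, for a Schr\"odinger equation. Part (ii) refines the rotation argument of \cite{C,CC09}.

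\subsection{Structure of the paper}
Section \ref{s2} describes $\cZ(I)$. Sections \ref{s3} and \ref{s4} bound $T^Q$ from below. Section \ref{s5} contains the nonlinear estimates. Theorem \ref{crit}(i) is proved in Section \ref{s6}, and the remaining statements in Section \ref{s7}. The appendix contains two elementary inequalities.

\section{Properties of linear trajectories joining $0$ to $0$}\label{s2}

Integrals without limits are taken over $x\in(0,L)$, and $[f]=f|_{x=L}-f|_{x=0}$. We use constantly the identities
\begin{gather}
\cL(fg)=f\cL g+g\cL f+3(f_xg_x)_x,\label{prod}\\
\frac d{dt}\int\chi f=\int(\chi\cL f+f\cL\chi)-[\chi f+\chi f_{xx}-\chi_xf_x+\chi_{xx}f].\label{green}
\end{gather}

Fix a pair $(k,l)$ with frequency $p$. The roots of $\eta-\eta^3=p$ are $(-2k-l,\,k-l,\,k+2l)/\sqrt{3N}$. All three satisfy $e^{i\eta L}=e^{2i\vartheta}$, where $\vartheta\in\{0,\pi/3,2\pi/3\}$ and $\vartheta\equiv\pi(k-l)/3\pmod\pi$. Let $\varphi$ solve
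\[
\varphi'''+\varphi'=ip\varphi,\qquad\varphi(0)=\varphi'(0)=0,\qquad\varphi''(0)=e^{-i\vartheta}.
\]
Then $\varphi(L)=\varphi'(L)=0$ and $\varphi''(L)=e^{i\vartheta}$. By \cite{R,CC09}, $\cS$ consists of the functions $\Psi=\Re\sum_jc_j\varphi_j(x)e^{-ip_jt}$ with $c_j\in\C$.

For $\Psi\in\cS$ set $H=\Psi_{xx}$. The equation $\cL\Psi=0$ gives
\begin{equation}\label{Hb}
\Psi=\Psi_x=H_x=H+H_{xx}=0\quad\text{at }x=0,L.
\end{equation}
Define $\sigma(t)$ and $\kappa(t)$ by $H(t,0)=\kappa+\sigma$ and $H(t,L)=\kappa-\sigma$, and put
\[
\theta_\Psi=\sigma\quad\text{if }3\nmid N,\qquad\theta_\Psi=\kappa'\quad\text{if }3\mid N.
\]
Since $N\equiv(k-l)^2\pmod3$, all the $\vartheta_j$ are nonzero in the first case. In the second case they all vanish, and $\sigma=0$. In both cases $\Psi\mapsto\theta_\Psi$ is an isomorphism from $\cS$ onto $\cP$.

For $y\in\cZ(0,T)$ set
\[
Z=-\int_t^\infty y\,ds,\qquad W=-(1+\partial_x^2)^2\int_t^\infty Z\,ds,\qquad w=W_x=-(Z+Z_{xx}).
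\]
We call $W$ the \emph{potential} of $y$. It is the only function that vanishes for large $t$ and satisfies $\cL W=0$ and $W_{xx}=y$. For $t\le0$ it is an affine function of $x-t$. As $\cL(w^2)=3(y^2)_x$, formulas \eqref{green} and \eqref{Hb} give
\begin{equation}\label{L1}
\frac d{dt}\int\Psi w^2=-3\int\Psi_xy^2-[Hw^2],\qquad
3Q_\Psi(y)=\int\Psi(0)w(0)^2-\int_0^T[Hw^2]\,dt .
\end{equation}
Here and below $f(t)$ stands for $f(t,\cdot)$.

We turn to the Fourier transform $\hat y(z,x)=\int_\R ye^{-izt}dt$. Let $\xi_1,\xi_2,\xi_3$ be the roots of $\xi^3-\xi=z$, and let $h(z)=\max_j|\Im\xi_j|$. If $\xi'$ is a root for $z'$, then $\prod_j|\xi'-\xi_j|=|z'-z|$. Hence
\begin{equation}\label{hold}
|h(z)-h(z')|\le|z-z'|^{1/3}.
\end{equation}
Put $z_0=2/(3\sqrt3)$, and note that $p_j<z_0$. On $[-z_0,z_0]$ we have $h=0$. For real $|z|>z_0$ the roots are a real number $\xi$ and two conjugate numbers $\zeta,\bar\zeta$, with
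\begin{equation}\label{roots}
\zeta=-\xi/2-ih,\qquad3\xi^2-1=4h^2+3,\qquad|z|=z_0\sqrt{1+h^2}\,(1+4h^2).
\end{equation}

The solution of $g'''+g'+izg=0$ with $(g,g',g'')(0)=(0,0,1)$ is
\[
g(x)=-\sum_j\frac{e^{i\xi_jx}}{3\xi_j^2-1}.
\]
It is entire in $z$. It is also a second divided difference in $\xi$, so that
\begin{equation}\label{gb}
|g^{(j)}(x)|\le CL^2(1+|z|)e^{Lh(z)}\qquad(0\le j\le3,\ 0\le x\le L),
\end{equation}
with $C$ absolute. Write $f^*(z)=\overline{f(\bar z)}$ and define
\begin{gather*}
F(z,x)=g'(L)g(x)-g(L)g'(x),\qquad\Gamma(z)=\prod_j(z^2-p_j^2),\\
A(z)=g'(L)=-i\sum_j\frac{\xi_je^{i\xi_jL}}{3\xi_j^2-1}.
\end{gather*}
Then $F_{xx}(z,0)=A(z)$. Expanding the products and using $\sum_j\xi_j=0$ gives $F_{xx}(z,L)=A^*(z)$.

\begin{lemma}\label{param}
The function $F/\Gamma$ is entire in $z$. Every $y\in\cZ(I)$ satisfies $\hat y=\hat vF/\Gamma$ for some $v\in C_c^\infty(I)$. Moreover, $\cZ(I)$ is infinite-dimensional.
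\end{lemma}

\begin{proof}
The solutions that vanish at $0$ are spanned by $g$ and $g'$. So $F(z,\cdot)$ spans the solutions that vanish at both ends, unless $g(L)=g'(L)=0$, in which case $F(z,\cdot)=0$.

This exceptional case occurs exactly when the roots are simple and the $e^{i\xi_jL}$ are equal. The roots are then real, with gaps $2\pi k/L$ and $2\pi l/L$, and $\sum\xi_j^2=2$ forces $k^2+kl+l^2=N$. So the exceptional points are the $\pm p_j$. At such a point
\[
\partial_zg(L)=-iLe^{i\xi_1L}\sum_j(3\xi_j^2-1)^{-2}\ne0.
\]
Hence $F/\Gamma$ is entire and never vanishes identically in $x$. It follows that $\hat y=\hat vF/\Gamma$ with $\hat v$ entire.

Since $\sum\Im\xi_j=0$, if one root has imaginary part $\mp h(z)$, the other two satisfy $\pm\Im\xi_j\ge0$. Consequently:
\begin{equation}\label{dom}
\text{in $A$ or in $A^*$, one exponential has modulus $e^{Lh}$ and the others have modulus at most $1$.}
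\end{equation}
Thus $\max(|A|,|A^*|)\ge1$ for large $|z|$, and there $|\hat v|\le|\Gamma|\,(|\hat y_{xx}(z,0)|+|\hat y_{xx}(z,L)|)$. The Paley--Wiener theorem gives $v\in C_c^\infty(I)$.

Conversely, $F$ has order at most $1/3$ in $z$. So $\hat y=\hat vF$ defines an element of $\cZ(I)$ for each real $v\in C_c^\infty(I)$ of Gevrey class $2$.
\end{proof}

Two more facts will be needed. First, $n$ is at most the number of divisors of $N$, so
\begin{equation}\label{div}
n=L^{o(1)}\quad\text{as }L\to\infty.
\end{equation}
Second, let $D$ be a monic polynomial of degree $M$, and let $G/D$ be entire. The function $\log|G/D|$ is subharmonic, and the mean of $\log|D|$ on a circle of radius $1/L$ is at least $-M\log L$. Hence
\begin{equation}\label{jen}
|(G/D)(z)|\le L^M\max_{|z'-z|=1/L}|G(z')|.
\end{equation}

\section{Attainable directions before the time $\pi/p$}\label{s3}

Fix a pair $(k,l)$, and let $\Psi=-\Re(\varphi e^{-ipt})$ and $T=\pi/p$. In this section, constants do not depend on $L$ or on the pair. We prove the following result.

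\begin{proposition}\label{one}
If $L$ exceeds an absolute constant, then $Q_\Psi\ge0$ on $\cZ(0,\pi/p)$.
\end{proposition}

For a function $G$ on $\R$, set
\[
\Lambda_v(G)=\Re\,\frac i{2\pi}\int_\R G(z)\hat v(z)\overline{\hat v(z-p)}\,dz .
\]
By Plancherel's theorem, every polynomial $R$ satisfies
\begin{equation}\label{sq}
\Lambda_v\big(R(z)R^*(z-p)\big)=\int_\R|R(-i\partial_t)v|^2\sin pt\,dt.
\end{equation}

\begin{lemma}\label{symb}
With $v$ as in Lemma \ref{param}, we have $3Q_\Psi(y)=2\Lambda_v(K)$, where
\[
K(z)=\frac{e^{i\vartheta}A^*(z)A(z-p)-e^{-i\vartheta}A(z)A^*(z-p)}{2i\,z(z-p)\Gamma(z)\Gamma(z-p)} .
\]
The function $K$ is entire, of order at most $1/3$, real on $\R$, and satisfies $K(p-z)=K(z)$.
\end{lemma}

\begin{proof}
Let $z\ne0,p$ be real, and let $Y_z=F(z,\cdot)/\Gamma(z)$. The solution $e^{izt}Y_z$ of $\cL y=0$ is the $x$-derivative of the solution $ie^{izt}(Y_z+Y_z'')/z$. Apply the polarized form of the first identity in \eqref{L1} to $e^{izt}Y_z$ and $\overline{e^{i(z-p)t}Y_{z-p}}$, with the weight $\varphi e^{-ipt}$. The integral on its left side does not depend on $t$, so
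\[
3\int Y_z\overline{Y_{z-p}}\,\varphi'=-\frac{[\varphi''Y_z''\overline{Y_{z-p}''}]}{z(z-p)}=-2iK(z).
\]
The left side extends to an entire function of $z$. The formula for $Q_\Psi$ follows from Plancherel's theorem, and the symmetry from $A(-z)=A^*(z)$.
\end{proof}

\begin{lemma}\label{cone}
Let $v\in C_c^\infty(0,\pi/p)$ satisfy $|\hat v(z)|\le C_ve^{-c_v|z|^{1/2}}$ on $\R$. If $G$ is entire, of order at most $1/3$, and nonnegative on $\R$, then $\Lambda_v(G)\ge0$.
\end{lemma}

\begin{proof}
For real $a,b$, put $R_\pm(z)=z-a+p/2\pm i\sqrt{b^2+p^2/4}$. Then
\[
(z-a)^2+b^2=\tfrac12\sum_\pm R_\pm(z)R_\pm^*(z-p).
\]
So a nonnegative polynomial is a positive combination of products $R(z)R^*(z-p)$, and \eqref{sq} settles the polynomial case.

In general, $G$ has a Hadamard product of genus zero, whose zeros can be grouped in conjugate or double pairs. The partial products are nonnegative polynomials, and they share a bound $C_Ge^{C_G|z|^{2/5}}$. We conclude by dominated convergence.
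\end{proof}

Introduce
\begin{equation}\label{d}
d=\frac{3pL}{2\pi}=(k-l)\Big(1-\frac{(k-l)^2}{3N}\Big),\qquad h_1=\tfrac12\sqrt{(d-3)_+}.
\end{equation}
As $(k-l)^2<N$, we have $d\ge\frac23(k-l)$. For large $L$ we have $0.99\le d\le L$. Also $T=3L/(2d)$, and $p^{1/3}=o(\sqrt d)$ as $L\to\infty$.

\begin{lemma}\label{Kb}
Fix $0<\eps<1/2$ and let $C_1=2\exp(2L(h_1+2\eps\sqrt d))$. For large $L$ and all $z\ge p/2$,
\[
K(z)+C_1\ge\exp\big(2(1-\eps)L\max(h(z),h_1)\big).
\]
\end{lemma}

\begin{proof}
If $h(z)\le h_1+\eps\sqrt d$, then $z\le CL^{3/2}$. By \eqref{hold}, \eqref{gb}, \eqref{div} and \eqref{jen},
\[
|K(z)|\le L^{4n+C}\exp\big(2L(h(z)+o(\sqrt d))\big)\le C_1/2,
\]
which is enough.

Now let $h(z)>h_1+\eps\sqrt d$. On $[z-p,z]$ we have $h\ge h_1+\frac\eps2\sqrt d$. So this interval lies in $(z_0,\infty)$, and $4h^2+3\ge(1+\eps^2)d$ on it. With the notation of \eqref{roots} and $\beta=\zeta/(3\zeta^2-1)$,
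\[
A=-i\beta e^{Lh-iL\xi/2}\big(1+O(e^{-Lh})\big),\qquad|\beta|\ge\frac c\xi,\qquad
\Big|\frac1\beta\frac{d\beta}{dz}\Big|=\frac{|3\zeta^2+1|}{|\zeta||3\zeta^2-1|^2}\le\frac C{\xi h^2}.
\]
Since $d\xi/dz=1/(4h^2+3)$, the argument of $\overline{A(z)}A(z-p)$ equals
\[
\delta=\big(1+O_\eps(L^{-1})\big)\frac L2\int_{z-p}^z\frac{dz'}{4h(z')^2+3}+O(e^{-Lh(z-p)}).
\]
We have $Lp/2=\pi d/3$. So the integral, multiplied by $L/2$, lies between $c/z$ and $\pi/(3(1+\eps^2))$. The last error term is $o(1/z)$, uniformly as $L\to\infty$. As $0\le\vartheta\le2\pi/3$, we obtain $\sin(\vartheta+\delta)\ge c_\eps/z$. Therefore
\[
K(z)\ge c_\eps(1+z)^{-4n-4}\exp\big(2L(h(z)-p^{1/3})\big).
\]
Since $1+z\le Ce^{3h(z)}$, $n=o(L)$ and $h(z)\ge\eps\sqrt d$, this exceeds $e^{2(1-\eps)Lh(z)}$ for large $L$.
\end{proof}

\begin{lemma}\label{expo}
Let $\mu=\sqrt d/4$ if $d\ge3$, and $\mu=2/5$ if $0.99\le d<3$. Let $z_*=8\mu d/(3e)$. There is an absolute constant $c_0>0$ such that
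\[
\mu\log(z/z_*)\le\max(h(z),h_1)-h_1-c_0\sqrt d\qquad\text{for all }z>0.
\]
\end{lemma}

\begin{proof}
Put $\bar h=\max(h(z),h_1)$. By \eqref{roots}, $z\le z_0\sqrt{1+\bar h^2}(1+4\bar h^2)$.

If $d<3$, then $h_1=0$. The inequality $1+s^2\le e^s$, valid for $s\ge0$, gives $\frac25\log(z/z_0)\le\bar h$. It remains to note that $z_*\ge0.388>0.385>z_0$.

If $d\ge3$, define $s>0$ by $\bar h^2+\frac34=s^2d$. Then $z\le4z_0s^3d^{3/2}$, that is, $z/z_*\le4es^3/\sqrt3$. Moreover $h_1^2+\frac34=d/4$, so $\bar h-h_1\ge(s-\frac12)\sqrt d$. Finally,
\[
\max_{s>0}\Big(\frac14\log\frac{4es^3}{\sqrt3}-s+\frac12\Big)=\frac14\log\frac{9\sqrt3}{16}<0,
\]
the maximum being attained at $s=3/4$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{one}]
By convolving $y$ in time with a narrow Gevrey mollifier, we may assume that $v$ satisfies the hypothesis of Lemma \ref{cone}. Set
\[
m=\lfloor(1-\eps)\mu L\rfloor,\qquad\gamma=z_*^{-2m}\exp\Big(\frac{2m}\mu(h_1+c_0\sqrt d)\Big).
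\]
Lemmas \ref{Kb} and \ref{expo} give $K(z)+C_1\ge\gamma z^{2m}\ge\gamma z^m(z-p)^m$ for $z\ge p/2$. By symmetry, $K+C_1-\gamma z^m(z-p)^m$ is nonnegative on $\R$. Lemma \ref{cone} and \eqref{sq} yield
\[
\Lambda_v(K)\ge\gamma\int_0^T|v^{(m)}|^2\sin pt\,dt-C_1\int_0^T|v|^2\sin pt\,dt.
\]
Since $z_*=4\mu L/(eT)$, we have
\[
\frac{(T/4)^m}{m!}\le z_*^{-m}\Big(\frac{\mu L}m\Big)^m\le z_*^{-m}e^{\eps\mu L+1}.
\]
By Lemma \ref{poinc}, it therefore suffices to check that $\gamma z_*^{2m}L^{-C}e^{-2\eps\mu L-2}\ge C_1$. As $h_1,\mu\le\sqrt d$, the logarithm of the ratio of the two sides is at least
\[
2L\sqrt d\,(c_0-C\eps)-C\log L.
\]
This is positive if we fix $\eps$ small and then take $L$ large.
\end{proof}

\section{Attainable directions when $3$ divides $N$}\label{s4}

\begin{proposition}\label{two}
Assume that $3\mid N$ and that $L$ exceeds an absolute constant. If $\theta_\Psi\ge0$ on $[0,T]$, then $Q_\Psi\ge0$ on $\cZ(0,T)$.
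\end{proposition}

\begin{proof}
Write $\theta=\theta_\Psi=\sum c_\lambda e^{i\lambda t}$, where $\lambda$ runs over the $\pm p_j$, and normalize by $\max|c_\lambda|=1$. The $\lambda$ are multiples of $(3N)^{-3/2}$, so they are $L^{-3}$-separated.

Each pair has $k-l\ge3$. Since $4N=3(k+l)^2+(k-l)^2$ and $k+l\ge\sqrt N$, at most one pair has $k-l<N^{1/4}$. Hence \eqref{sharp}, \eqref{div} and \eqref{d} give $T\le(\frac34+o(1))L\le0.8L$.

Let $y\in\cZ(0,T)$, and let $Z$ and $w$ be as in Section \ref{s2}. The quantity $E=\int(Z_x^2-Z^2)$ satisfies $E'=2\int wy=[w^2]$. As $\sigma=0$, formula \eqref{L1} becomes
\begin{equation}\label{QE}
3Q_\Psi(y)=\int_0^T\theta E\,dt+O\big(L^C\|Z(0)\|_{H^2}^2\big).
\end{equation}
Set $\rho^2=\int_0^T\theta\|Z\|_{H^1}^2dt$. A quantity is called \emph{negligible} if it is $O(e^{-L^c}\rho)$ for some $c>0$ independent of $L,\theta,y$. By \eqref{div}, this notion is insensitive to factors $L^{Cn}$. All cutoffs below are of Gevrey class $2$.

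\step{Step 1: A rough bound on the traces}
Let $|\Im z|\le1$ and $\phi\in C_c^\infty(0,L)$. From $y=-(Z_x+Z_{xxx})$ we get
\[
\Big|e^{izT/2}\int\widehat{\theta y}(z)\,\phi\Big|\le L^Ce^{T|\Im z|/2}\rho\,\|\phi\|_{H^3}.
\]
Now $\widehat{\theta y}(z)=\sum c_\lambda\hat y(z-\lambda)$, and $\partial_x^3+\partial_x+i(z-\lambda)$ annihilates $\hat y(z-\lambda)$. Choose $\lambda_0$ with $|c_{\lambda_0}|=1$, and apply the product of these operators over $\lambda\ne\lambda_0$. After a real shift of $z$, we find
\[
\Big|e^{izT/2}\int\hat y(z)\,\phi\Big|\le(L(2+|z|))^{Cn}e^{T|\Im z|/2}\rho\,\|\phi\|_{H^{6n}}.
\]
Let $G$ solve $G'''+G'-izG=0$ with data $(1,0,0)$ at $0$. Let $\chi$ equal $1$ near $0$ and vanish for $x\ge(2+|z|)^{-1/3}$. For $\phi=(\partial_x^3+\partial_x-iz)(\chi G)$, we have $\int\hat y(z)\phi=-\hat y_{xx}(z,0)$ and $\|\phi\|_{H^{6n}}\le(L(2+|z|))^{Cn}$. The same argument applies at $x=L$. Thus
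\begin{equation}\label{tr}
|e^{izT/2}\hat y_{xx}(z,x_0)|\le(L(2+|z|))^{Cn}e^{T|\Im z|/2}\rho\qquad(x_0=0,L).
\end{equation}

\step{Step 2: Low frequencies are negligible}
Fix a small $\delta>0$, and let $\Omega=\{|\Re z|\le z_0+\delta,\ |\Im z|\le\delta\}$. Each $z\in\Omega$ has a root $a+ib$ with $|a|\le0.6$. If $|b|<\delta/2$, then $|\Re z|\le z_0+\delta^2$ and $|\Im z|<\delta$. Hence $h\ge\delta/2$ on $\partial\Omega$.

By \eqref{dom}, $\max(|A|,|A^*|)\ge ce^{L\delta/2}$ on $\partial\Omega$. Lemma \ref{param}, \eqref{tr}, the bound $T\le0.8L$ and the maximum principle now give
\[
|e^{izT/2}\hat v|\le L^{Cn}e^{-L\delta/10}\rho\quad\text{in }\Omega.
\]
On a fixed smaller complex neighborhood of $[-z_0,z_0]$ we have $2h(z)+|\Im z|\le\delta/20$. There, by \eqref{gb} and \eqref{jen}, the functions $\hat y,\hat y_x,\hat y_{xx}$ are negligible. In particular $Z(t)$, which equals $-\hat y(0,\cdot)$ for $t\le0$, is negligible in $H^2$ for these $t$.

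Let $\chi_0(z)$ be a cutoff supported in the real part of this neighborhood and equal to $1$ near $[-z_0,z_0]$. By Cauchy's estimates, the inverse Fourier transform of $\chi_0\hat y$ is negligible in $L^1(\R_t)$. So $Z$ differs by a uniformly negligible function from $Z^+$, defined by $\hat Z^+=(1-\chi_0)\hat y/(iz)$.

On the support of $1-\chi_0$ we have $h\ge c|z|^{1/3}$. The Dirichlet conditions give
\begin{equation}\label{three}
\hat Z^+(z,x)=b(z)\big(e^{i\xi x}-e^{i\bar\zeta x}-e^{i\xi L}e^{i\zeta(x-L)}+O(e^{-Lh})\big).
\end{equation}
The same expansion for the second derivative at $x=0$ shows that $|b|\le C|\hat y_{xx}(z,0)|$. Define the free wave
\[
U(t,x)=\frac1{2\pi}\int_\R b(z)e^{i(zt+\xi x)}dz\qquad(x\in\R).
\]
By \eqref{tr}, $\|U(t)\|_{H^{-Cn}(\R)}\le L^{Cn}\rho$. Moreover $Z-U$ is negligible at distance at least $D/2$ from both ends, where $D=L^{1/4}$.

\step{Step 3: Small spatial frequencies}
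We claim that, as $L\to\infty$ and uniformly for $|\xi_0|\le1.1$,
\begin{equation}\label{claim}
\int_0^T\theta\,\Big|\int Ze^{-i\xi_0x}\Big|^2dt=o(\rho^2).
\end{equation}
Fix $\eps>0$, on which constants may now depend. Let $\chi$ rise from $0$ to $1$ on $[\eps/2,\eps]$. Inserting the factor $\chi(x)\chi(L-x)$ changes the inner integral by at most $\sqrt{2\eps}\,\|Z\|$.

Now substitute \eqref{three} and integrate by parts once in $x$. Up to a negligible error, the inner integral becomes $I_0(t)+I_L(t)$, with one term from each end. The first is
\[
I_0(t)=\frac1{2\pi}\int_\R b(z)a(\xi)e^{izt}dz,
\]
where
\[
a(\xi)=\chi_1(\xi)\big(G_0(\xi-\xi_0)-G_0(\bar\zeta-\xi_0)\big),\qquad G_0(\alpha)=\frac i\alpha\int e^{i\alpha x}\chi'(x).
\]
The cutoff $\chi_1$ equals $1$ where $b\ne0$, and vanishes near $\{|\xi|\le2/\sqrt3\}$. Since $1.1<2/\sqrt3$, we have $|a^{(j)}(\xi)|\le C^{j+1}j!^2e^{-c|\xi|^{1/2}}$. For every $s\in\R$,
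\[
I_0(t)=\frac1{2\pi}\int_\R U(s,x)\psi_{t-s}(x)\,dx,\qquad\psi_\tau(x)=\int_\R a(\xi)e^{i(\xi^3-\xi)\tau-i\xi x}d\xi .
\]

Let $D\le\tau\le L^{1/2}$. For $x\le D$, the derivative of the phase is at least $c(\xi^2\tau+|x|)$ on the support of $a$. Integrating by parts $j$ times and optimizing in $j$ gives $|\psi_\tau(x)|\le Ce^{-c(\tau+|x|)^{1/2}}$. For $x\ge L/2$, the same argument applies to the part $|\xi|\le\frac13(x/\tau)^{1/2}$, and the decay of $a$ bounds the rest by $Ce^{-cx^{1/8}}$. Taking $j$ derivatives in $x$ costs at most a factor $(Cj)^{Cj}$.

Let $\chi_2$ be a cutoff equal to $1$ on $[D,L/2]$ and supported in $[D/2,3L/4]$. The preceding bounds show that $\|(1-\chi_2)\psi_\tau\|_{H^{Cn}}\le e^{-L^c}$. So, with a negligible error, we may replace $U(s)$ by $\chi_2Z(s)$ in the formula for $I_0$.

On the support of $a$, the map $\xi\mapsto\xi^3-\xi$ is injective with derivative at least $3$. Plancherel's theorem in $t$ and in $x$ then gives, for any interval $J$ with $J-s\subset[D,L^{1/2}]$,
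\begin{equation}\label{prop}
\int_J|I_0|^2dt\le C\|Z(s)\|^2+O(e^{-L^c}\rho^2).
\end{equation}
Cover $[0,T]$ by consecutive intervals $J=[t_J,t_J+D]$, and let $J^*=[t_J-24n^3D,\,t_J-D]$. For large $L$, \eqref{prop} holds for every $s\in J^*$. By Lemma \ref{turan}, $\sup_J|\theta|\le Cn^3D^{-1}\int_{J^*}|\theta|$. Each $s$ lies in at most $Cn^3$ of the intervals $J^*$, and $Z(s)$ is negligible for $s\le0$. Summing over $J$,
\[
\int_0^T\theta|I_0|^2dt\le Cn^6D^{-1}\rho^2+O(e^{-L^c}\rho^2)=o(\rho^2).
\]
The term $I_L$ is treated in the same way, exchanging $x$ with $L-x$ and past with future. As $\eps$ is arbitrary, \eqref{claim} follows.

\step{Step 4: Conclusion}
Extend $Z(t)\in H^1_0(0,L)$ by zero. Plancherel's theorem gives
\[
E\ge c\|Z\|_{H^1}^2-C\int_{|\xi_0|\le1.1}\Big|\int Ze^{-i\xi_0x}\Big|^2d\xi_0.
\]
By \eqref{QE}, Step 2 and \eqref{claim}, we obtain $3Q_\Psi(y)\ge(c-o(1))\rho^2$.
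\end{proof}

\section{Useful estimates for the nonlinear system}\label{s5}

From now on $L$ is fixed, and constants may depend on $L,T,\Psi$. We recall two facts about well-posedness. Let $X_T=C([0,T];L^2)\cap L^2(0,T;H^1_0)$.

First, the linearized problem with a source $f$ defines a bounded map $(y_0,u,f)\mapsto y$ from $L^2\times L^2\times L^1(0,T;L^2)$ to $X_T$. The bilinear map $(y,\tilde y)\mapsto(y\tilde y)_x$ is bounded from $X_T\times X_T$ to $L^1(0,T;L^2)$ \cite{R}. So, when $\eps=\|y_0\|+\|u\|_{L^2}$ is small, the solution of \eqref{kdv} depends analytically on the data, and $\|y\|_{X_T}\le C\eps$.

Second, this solution is smooth if $y_0\in C_c^\infty(0,L)$ and $u\in C_c^\infty(0,T)$ \cite{BSZ}.

The next lemma is \cite[Lemma 4.1]{ZL}, where it is stated for $T\le1$.

\begin{lemma}\label{lift}
Let $y$ be a smooth solution of \eqref{kdv} with $\eps$ small. There is a smooth function $W$ such that, with $w=W_x$,
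\begin{equation}\label{miura}
W_{xx}+w^2=-y/6,\qquad\cL W=2w^3,
\end{equation}
and $\|W(t)\|_{H^2}\le C(\|y(t)\|+\|u\|_{L^2(t,T)})\le C\eps$ for $0\le t\le T$.
\end{lemma}

\begin{proof}
Let $q=y/6$. Solve the system $f_t=q_xf-f_x$, $f_{xt}=q_{xx}f-q_xf_x$ along $x=0$, with $(f,f_x)(T,0)=(1,0)$. Extend $f$ by $f_{xx}=-qf$. The function $R=f_t-q_xf+(1+2q)f_x$ has zero Cauchy data at $x=0$, and
\[
R_{xx}+qR=-(\cL q+6qq_x)f=0.
\]
So $R=0$.

For $f_1=f-1$, the spatial equation gives $\|f_1(T)\|_{H^2}\le C\|q(T)\|$ and $\|f_1\|_{H^2}\le C(\|f_1\|+\|q\|)$. The equation $R=0$ gives
\[
\|\partial_tf_1\|\le C\|q_x\|+C(1+\|q_x\|)\|f_1\|_{H^2}.
\]
Gronwall's lemma on $[t,T]$ bounds $\|f_1(t)\|_{H^2}$ by a constant times the energy norm of $y$ on $[t,T]$. Take $W=\log f$.
\end{proof}

We call $W$ the \emph{lift} of $y$. Let $\nu=1$ if $3\nmid N$, and $\nu=0$ if $3\mid N$. With $\partial_x^{-1}W=\int_0^xW$, define
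\begin{align*}
\|W\|_*^2&=\|W(0)\|_{H^2}^2+\sum_{j=0}^\nu\int_0^T\big(\|\partial_x^jW\|^2+|\partial_x^jW(t,0)|^2+|\partial_x^jW(t,L)|^2\big)dt,\\
|W|_\flat&=\|W(0)\|_{H^2}+\|\partial_x^{\nu-1}W\|_{L^2(0,T;L^\infty)}.
\end{align*}
Let $\mathcal H$ be the completion of $C^\infty([0,T]\times[0,L])$ for $\|\cdot\|_*$. An element of $\mathcal H$ consists of a function together with an initial value and boundary values. Let $\mathcal X\subset\mathcal H$ be the closure of the set of potentials of elements of $\cZ(0,T)$.

\begin{proposition}\label{gard}
Assume that $\theta_\Psi>0$ on $[0,T]$. There is a bounded quadratic form $\cF$ on $\mathcal H$ with the following properties.
\begin{enumerate}
\item[(a)] $\cF(W)\ge c\|W\|_*^2-C|W|_\flat^2$ on $\mathcal H$.
\item[(b)] $\cF(W)=3Q_\Psi(y)$ if $W$ is the potential of $y\in\cZ(0,T)$.
\item[(c)] If $W$ is the lift of a smooth solution $y$ of \eqref{kdv} with $\eps$ small, then
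\[
\Big|\frac16\int\Psi(0)y_0+\cF(W)\Big|\le C\big(\eps\|W\|_*^2+\|y(T)\|\big).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
\step{Step 1: Construction of $\cF$}
Let $W$ be a potential. If $\chi(t,x)$ is affine in $x$, then \eqref{prod} and \eqref{green} give
\begin{equation}\label{L2}
\frac d{dt}\int\chi W^2=\int(W^2\cL\chi-3\chi_xw^2)+[\chi(w^2-W^2)+2\chi_xWw].
\end{equation}
For $x_0\in\{0,L\}$, the function $V=\int_{x_0}^xW$ satisfies $\cL V=W(t,x_0)$. Take $\chi=\beta(t)(x-L+x_0)$, which vanishes at the other end. Then
\begin{equation}\label{L3}
\frac d{dt}\int\chi V^2=\beta\big(LW(t,x_0)^2-3\|W\|^2\big)+\int\big(V^2\cL\chi+2\chi VW(t,x_0)\big)+2\beta[VW].
\end{equation}
For an arbitrary $W$, let $\cG_\chi(W)$ be the integral over $(0,T)$ of the right side of \eqref{L2}, plus $\int\chi(0)W(0)^2$. Define $\cG_{\beta,x_0}(W)$ from \eqref{L3} in the same way, with $V$ in place of $W$ in the initial term. These forms vanish on potentials.

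Adding $\cG_\kappa$ to the expression for $3Q_\Psi$ in \eqref{L1} produces
\[
\cF_0(W)=\int_0^T\Big(\sigma\big(w(t,0)^2+w(t,L)^2\big)+\kappa'\|W\|^2-\kappa[W^2]\Big)dt+\int\big(\kappa W^2+\Psi w^2\big)\Big|_{t=0}.
\]
Let $\lambda>0$ be small. If $\nu=1$, set $\cF=\cF_0+\lambda\cG_{-x}$. Up to $O(\|W\|_*|W|_\flat)$, it equals
\[
\int_0^T\big(\sigma w(t,0)^2+(\sigma-\lambda L)w(t,L)^2+3\lambda\|w\|^2\big)dt.
\]
If $\nu=0$, set $\cF=\cF_0+\cG_{(\lambda+\kappa)/L,\,L}+\cG_{(\lambda-\kappa)/L,\,0}$. Up to the same error, it equals
\[
\int_0^T\big((\kappa'-6\lambda/L)\|W\|^2+\lambda W(t,0)^2+\lambda W(t,L)^2\big)dt.
\]
This proves (a) and (b).

\step{Step 2: Nonlinear identities}
Let $W$ be a lift. Write $\approx$ for equality up to $O(\eps\|W\|_*^2+\|y(T)\|)$. We use the bounds
\begin{equation}\label{gn}
\|W\|_\infty+\|w\|_\infty\le C\eps,\qquad\|w\|^2\le C\|W\|\,\|W\|_{H^2}\le C\eps\|W\|.
\end{equation}
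Set
\[
S=\sinh2W,\qquad B=\cosh2W-1,\qquad\tW=\tfrac12(1-e^{-2W}),\qquad\tV=\int_{x_0}^x\tW.
\]
By \eqref{miura}, $\cL e^{\pm2W}=6(e^{\pm2W}w^2)_x$, and $W_{xx}=-w^2$ at both ends. Hence, at both ends,
\begin{equation}\label{bd}
6Sw^2-S_{xx}=6(1+B)w^2-B_{xx}=2e^{2W}w^2,\qquad\tW_{xx}=-3e^{-2W}w^2 .
\end{equation}
For $\chi$ affine in $x$, it follows from \eqref{green} that
\begin{equation}\label{N2}
\frac d{dt}\int\chi B=\int\big(B\cL\chi-6\chi_x(1+B)w^2\big)+[\chi(2e^{2W}w^2-B)+\chi_xB_x].
\end{equation}
We have $B=2W^2(1+O(\eps))$ and $B_x=4Ww(1+O(\eps))$. So if $\nu=1$, the choice $\chi=-x$ gives $\cG_{-x}(W)\approx0$. In both cases, the choice $\chi=\kappa$ gives
\begin{equation}\label{kap}
-\int_0^T\kappa[e^{2W}w^2]dt\approx\int_0^T\big(\kappa'\|W\|^2-\kappa[W^2]\big)dt+\kappa(0)\|W(0)\|^2.
\end{equation}

Next, \eqref{bd} gives $\cL\tV=\tW(t,x_0)-3e^{-2W}w^2$. So $(\tV,\tW)$ satisfies \eqref{L3} with the additional term $-6\int\chi\tV e^{-2W}w^2$. By \eqref{gn}, this term is $O(\eps\|W\|^2)$. As $\tW=W(1+O(\eps))$, we get $\cG_{\beta,x_0}(W)\approx0$. Thus $\cF(W)\approx\cF_0(W)$.

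\step{Step 3: Proof of \textup{(c)}}
Take $x_0=0$. By \eqref{green}, \eqref{Hb} and \eqref{bd},
\[
\frac d{dt}\int HS=2[He^{2W}w^2]-6\int H_xSw^2.
\]
The last term is removed as in \cite[Section 5]{ZL}. Formula \eqref{prod} gives
\[
\cL(\tV B)=-3Sw^2+B\tW(t,0)+\big(6\tV(1+B)w^2+3\tW B_x\big)_x .
\]
Hence $J=\int(HS-2H_x\tV B)$ satisfies
\begin{multline*}
J'-2[He^{2W}w^2]=-2\tW(t,0)\int H_xB+2\int H_{xx}\big(6\tV(1+B)w^2+3\tW B_x\big)\\
-2[H_{xx}(\tV B)_x-H_{xxx}\tV B].
\end{multline*}
By \eqref{gn} and $|\tV|\le C\|W\|$, the right side is $O\big(\eps(\|W\|^2+W(t,0)^2+W(t,L)^2)\big)$.

We have $J(T)\approx0$. Moreover, by \eqref{Hb} and \eqref{miura},
\[
J(0)\approx2\int H(0)W(0)=-2\int\Psi(0)\big(y_0/6+w(0)^2\big).
\]
Therefore
\[
\int\Psi(0)\big(y_0/6+w(0)^2\big)-\int_0^T[He^{2W}w^2]dt\approx0.
\]
Write $H=\kappa\pm\sigma$ at the two ends and use \eqref{kap}. In the terms containing $\sigma$, which occur only when $\nu=1$, the factor $e^{2W}$ may be dropped. We obtain $\frac16\int\Psi(0)y_0+\cF_0(W)\approx0$.
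\end{proof}

\begin{lemma}\label{comp}
Let $(W_j)$ be smooth functions, bounded in $\mathcal H$. Assume that $\cL W_j$ is bounded in $L^2(0,T;L^1)$ and that $\|\partial_x^2W_j(0)\|\to0$. Then a subsequence is Cauchy for $|\cdot|_\flat$.

Consequently, in the setting of Proposition \ref{gard}, every subspace of $\mathcal X$ on which $\cF\le0$ is finite-dimensional.
\end{lemma}

\begin{proof}
A subsequence of $W_j(0)$ converges in $H^2$ to an affine function. The sequence $W_j$ is bounded in $L^2(0,T;H^\nu)$, and $\partial_tW_j$ is bounded in $L^2(0,T;H^{-3})$. By the Aubin--Lions lemma, $W_j$ is precompact in $L^2(0,T;H^{-3})$. We conclude with Ehrling's inequality $\|\partial_x^{\nu-1}f\|_\infty\le\delta\|f\|_{H^\nu}+C_\delta\|f\|_{H^{-3}}$.

In particular, the unit ball of $\mathcal X$ is precompact for $|\cdot|_\flat$. On a subspace where $\cF\le0$, property (a) gives $\|\cdot\|_*\le C|\cdot|_\flat$, so the dimension is finite.
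\end{proof}

\begin{lemma}\label{sign}
If $\theta_\Psi$ is positive at a point of an open interval $I$, then $Q_\Psi(y)>0$ for some $y\in\cZ(I)$.
\end{lemma}

\begin{proof}
After shrinking and translating, we may assume that $I=(0,T)$ and $\theta_\Psi>0$ on $[0,T]$. Since $\cZ(I)$ is infinite-dimensional, Lemma \ref{comp} shows that $Q_\Psi$ is not nonpositive on it.
\end{proof}

\section{Obstruction to local null controllability before the time $T^Q$}\label{s6}

\begin{proof}[Proof of Theorem \ref{crit}\textup{(i)}]
\step{Step 1: Choice of the direction}
Choose $\delta>0$ and $\Psi_0\in\cS\setminus\{0\}$ with $Q_{\Psi_0}\ge0$ on $\cZ(0,T+2\delta)$. Lemma \ref{sign}, applied to $-\Psi_0$, shows that $\theta_{\Psi_0}\ge0$ on $[0,T+2\delta]$. Put
\[
T_1=T+\delta,\qquad\Psi=\int_0^\delta\Psi_0(\cdot+s)\,ds.
\]
Then $\theta_\Psi>0$ on $[0,T_1]$, and $Q_\Psi\ge0$ on $\cZ(0,T_1)$. We apply Section \ref{s5} on $[0,T_1]$, so that $\cF\ge0$ on $\mathcal X$. Fix $\psi\in C_c^\infty(0,L)$ with $\int\Psi(0)\psi=6$.

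Suppose that the conclusion fails. By density, there are $r_j\to0^+$ and $u_j\in C_c^\infty(0,T)$ with $\|u_j\|_{L^2}\to0$, such that the solutions $y_j$ starting from $r_j\psi$ satisfy $\|y_j(T)\|=o(r_j)$. Continue $y_j$ up to $T_1$ with zero control. Let $W_j$ be its lift, and let $\rho_j=\|W_j\|_*$, which tends to $0$. By Proposition \ref{gard}(c),
\[
r_j+\cF(W_j)=o(\rho_j^2+r_j).
\]
So $\rho_j>0$ and $r_j=O(\rho_j^2)=o(\rho_j)$. Also $\limsup\cF(W_j/\rho_j)\le0$.

By \eqref{miura} and \eqref{gn}, the sequence $W_j/\rho_j$ satisfies the hypotheses of Lemma \ref{comp}. Along a subsequence, it converges to some $W$, weakly in $\mathcal H$ and strongly for $|\cdot|_\flat$. The initial value of $W$ is affine. By Lemma \ref{lift}, $W$ and its boundary values vanish for $t>T$.

\step{Step 2: The limit is a linear trajectory}
By \eqref{green} and \eqref{bd}, each lift satisfies, for smooth $\chi$,
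\[
\frac d{dt}\int\chi\tW_j=\int\big(\tW_j\cL\chi+3\chi_xe^{-2W_j}w_j^2\big)-[(\chi+\chi_{xx})\tW_j-\chi_x\partial_x\tW_j].
\]
If $\nu=0$, we only use functions $\chi$ with $\chi_x=0$ at both ends. Divide by $\rho_j$. By \eqref{gn}, the quadratic term tends to zero.

Extend $W$ by zero for $t\ge T_1$, and by $W(0,x-t)$ for $t<0$, using the affine expression of its initial value. In the limit we find, for all such $\chi\in C_c^\infty(\R\times[0,L])$,
\[
\int_\R\Big(\int W\cL\chi-[(\chi+\chi_{xx})W-\chi_xw]\Big)dt=0.
\]
The bracket involves the boundary components of $W\in\mathcal H$.

Convolve in time with a mollifier supported in $(0,\alpha)$, where $\alpha$ is small. The result $W^\alpha$ solves $\cL W^\alpha=0$ and is smooth in $t$, hence smooth in both variables. Compare the last identity with \eqref{green}. The boundary values of $\chi$ and $\chi_{xx}$ are arbitrary, and so are those of $\chi_x$ if $\nu=1$. It follows that $W^\alpha_{xx}=0$ at both ends, and that the traces of $W^\alpha$ are the mollified boundary components of $W$.

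So $W^\alpha$ is the potential of $y^\alpha=W^\alpha_{xx}\in\cZ(0,T_1)$, and $W^\alpha\to W$ in $\mathcal H$. The same holds for translates. Hence $W(\cdot-s)\in\mathcal X$ for $0\le s<\delta$.

\step{Step 3: Contradiction}
By weak convergence and Proposition \ref{gard}(a),
\[
\cF(W_j/\rho_j)=\cF(W)+\cF(W_j/\rho_j-W)+o(1)\ge\cF(W)+c\|W_j/\rho_j-W\|_*^2+o(1).
\]
Since $\cF(W)\ge0$, the convergence is strong. So $\|W\|_*=1$ and $\cF(W)=0$.

The functions $P_\alpha(s)=Q_{\Psi_0}(y^\alpha(\cdot-s))$ belong to $\cP$ and are nonnegative on $[0,\delta]$. Their integrals over $[0,\delta]$ equal $Q_\Psi(y^\alpha)$, which tends to $\cF(W)/3=0$. As $\cP$ is finite-dimensional, $P_\alpha\to0$ uniformly on $\R$. Hence, for $0\le s<\delta$,
\[
\cF(W(\cdot-s))=3\lim_{\alpha\to0}\int_0^\delta P_\alpha(s+s')\,ds'=0.
\]
The zero set of the nonnegative form $\cF$ on $\mathcal X$ is a subspace, and it is finite-dimensional by Lemma \ref{comp}. But the translates $W(\cdot-s)$ are linearly independent, because their time supports have different upper endpoints. This is a contradiction.
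\end{proof}

\section{Controllability after the threshold}\label{s7}

Define $\bQ(y)=\big(\int_\R\int y^2\varphi_j'e^{-ip_jt}dt\big)_{j\le n}\in\C^n$. Replacing $y$ by $y(\cdot-s)$ multiplies the $j$th component by $e^{-ip_js}$.

By Lemma \ref{sign}, no component of $\bQ$ vanishes identically on any $\cZ(I)$. The components are polynomials in $y$, so every $\cZ(I)$ contains an element at which none of them vanishes.

\begin{lemma}\label{reg}
Let $y^1,\dots,y^m\in\cZ(0,T)$ have disjoint time supports. Assume that the vectors $\bQ(y^i)$ span $\C^n$ over $\R$ and have sum zero. Then the conclusion of Theorem \ref{crit}\textup{(ii)} holds at time $T$.
\end{lemma}

\begin{proof}
For $a\in\R^m$, let $y_a=\sum a_iy^i$ and $u_a=\partial_xy_a(\cdot,L)$. Let $R:\M^\perp\to L^2(0,T)$ be a bounded right inverse of the linear end-point map. Let $\mathcal E(y_0,u)=y(T)$ be the nonlinear end-point map. Since $u_a$ steers the linearized system from $0$ to $0$, the map
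\[
\Theta(\eps,f,a,g)=\eps^{-2}\mathcal E(\eps^2f,\ \eps u_a+\eps^2Rg)
\]
extends analytically to $\eps=0$. We have $\Theta(0,0,a,g)=g+Y_a(T)$, where $Y_a$ solves $\cL Y_a=-y_a\partial_xy_a$ with zero initial and boundary data.

By \eqref{green}, $\int Y_a(T)\Psi(T)=\frac12Q_\Psi(y_a)$ for all $\Psi\in\cS$. So the projection of $Y_a(T)$ on $\M$ is the image of $\bQ(y_a)=\sum a_i^2\bQ(y^i)$ under a linear isomorphism.

At $a=(1,\dots,1)$ and $g=-Y_a(T)\in\M^\perp$, the map $\Theta(0,0,\cdot,\cdot)$ therefore vanishes and has a surjective derivative. The implicit function theorem provides $r>0$ with the following property: whenever $|\eps|,\|f\|,\|f_T\|\le r$, the equation $\Theta(\eps,f,a,g)=f_T$ has a solution $(a,g)$ in a fixed bounded set. Take $\eps^2=(\|y_0\|+\|y_T\|)/r$, $f=y_0/\eps^2$ and $f_T=y_T/\eps^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{crit}\textup{(ii)}]
Let $T>T^\sharp$. The vectors $e(t)=(e^{-ip_jt})_j$, $0<t<T$, lie in no closed half-space through the origin. So they generate $\C^n$ as a convex cone. Choose finitely many of them that span $\C^n$, and write the negative of their sum as a positive combination. This gives distinct times $t_i\in(0,T)$ and weights $\alpha_i>0$ such that the $e(t_i)$ span $\C^n$ and $\sum\alpha_ie(t_i)=0$.

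Take $y\in\cZ(-\delta,\delta)$, with $\delta$ small, such that no component of $\bQ(y)$ vanishes. Lemma \ref{reg} applies to $y^i=\sqrt{\alpha_i}\,y(\cdot-t_i)$.

Now let $n=1$ and $T^Q<T_1<T$. By Dines's theorem \cite{D}, the joint range of two real quadratic forms is convex. So $\bQ(\cZ(0,T_1))$ is a convex cone in $\C$. It lies in no closed half-plane through the origin, and hence equals $\C$.

Choose two translates $y^1,y^2\in\cZ(T_1,T)$ of one trajectory, with disjoint supports and with $\bQ(y^1),\bQ(y^2)$ independent over $\R$. Then choose $y^3\in\cZ(0,T_1)$ with $\bQ(y^3)=-\bQ(y^1)-\bQ(y^2)$, and apply Lemma \ref{reg}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Theorem \ref{crit} gives $T^Q\le T_{\min}\le T^\sharp$. For large $L$, Proposition \ref{one} gives $T^Q\ge\pi/p_1$. This proves (c), and (a) follows by \eqref{sharp}. If $3\mid N$, Proposition \ref{two} gives $T^Q\ge T^\sharp$, which proves (b).
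\end{proof}

\appendix
\section{On two elementary inequalities}

\begin{lemma}\label{poinc}
For $m\ge4$ and $v\in C_c^\infty(0,T)$,
\[
\int_0^T|v|^2\sin\frac{\pi t}T\,dt\le CT^4\Big(1+\frac mT\Big)^6\Big(\frac{(T/4)^m}{m!}\Big)^2\int_0^T|v^{(m)}|^2\sin\frac{\pi t}T\,dt,
\]
where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
Let $z\in\R$ and $j\ge1$. Let $\Pi$ interpolate $e^{-izt}$ at the $j$ Chebyshev nodes of $[0,T]$. Then $|e^{-izt}-\Pi|\le2|z|^j(T/4)^j/j!$. Since $v^{(j)}$ is orthogonal to $\Pi$, we obtain
\[
|\hat v(z)|\le2\frac{(T/4)^j}{j!}\|v^{(j)}\|_{L^1}.
\]
Apply this to $v$ with $j=m-1$, and to $v''$ with $j=m-3$. Fourier inversion gives
\[
\|v\|_\infty\le C\Big(1+\frac mT\Big)^3\frac{(T/4)^m}{m!}\|v^{(m-1)}\|_{L^1}.
\]
As $v^{(m-1)}$ has mean zero,
\[
\|v^{(m-1)}\|_{L^1}\le2\|v^{(m-1)}-v^{(m-1)}(T/2)\|_{L^1}\le T\int_0^T|v^{(m)}|\sin\frac{\pi t}T\,dt.
\]
The Cauchy--Schwarz inequality completes the proof.
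\end{proof}

The last lemma uses a device from Tur\'an's power sum method, in a form that goes back to Hal\'asz.

\begin{lemma}\label{turan}
Let $\theta$ be a sum of $M\ge2$ exponentials $c_\lambda e^{i\lambda t}$ with real $\lambda$. For all $t\in\R$ and $D>0$,
\[
|\theta(t)|\le\frac{e^2M^3}D\int_{t-3M^3D}^{t-2D}|\theta(s)|\,ds.
\]
\end{lemma}

\begin{proof}
Let $r=1-1/M$ and $\Pi(X)=(1-X)\sum_{0\le j<M^2}(rX)^j$. On the unit circle,
\[
|\Pi|\le\frac2{1+r}(1+r^{M^2})\le(1+1/M)^2.
\]
For $s\in\R$, the polynomial $\prod_\lambda\Pi(e^{i\lambda s}X)$ therefore has coefficients bounded by $e^2$. It has degree $M^3$ and constant term $1$, and it vanishes at each $e^{-i\lambda s}$. Hence $|\theta(t)|\le e^2\sum_{j=1}^{M^3}|\theta(t-js)|$. Average over $s\in[2D,3D]$.
\end{proof}

\end{document}
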